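\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Zb}{\breve{\mathbb{Z}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
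\newcommand{\Det}{\mathrm{Det}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Mel}{\mathrm{Mel}}
\newcommand{\lead}{\mathrm{lead}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\ind}{ind}
\numberwithin{equation}{section}

\title[The main conjecture for local fields]{The equivariant main conjecture for local fields of any characteristic with perfect residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a complete discretely valued field with perfect residue field of characteristic $p>0$, and let $L/K$ be a finite Galois extension. We formulate and prove an equivariant main conjecture for $L/K$. It expresses the characteristic element of the Dieudonn\'e module of the principal units of $L$ through Galois Gauss sums, viewed as isocrystals of rank one. There is no restriction on $p$, on the Galois group, on the ramification, or on the characteristic of $K$. For finite extensions of $\Q_p$ we also obtain Nickel's main conjecture in its original form, which he proved for tamely ramified extensions.
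\end{abstract}

\maketitle

\section{Introduction}

By the work of Fr\"ohlich and Taylor \cite{Ta}, Galois Gauss sums govern the Galois module structure of rings of integers in tame extensions. Under wild ramification they should govern the multiplicative group instead. For a Galois extension $L/K$ of $p$-adic fields this expectation is made precise by the epsilon constant conjecture of Breuning \cite{Br}, which belongs to the framework of Fukaya and Kato \cite{FK}.

Nickel \cite{Ni} gave it an Iwasawa-theoretic form. Let $p$ be odd, let $L_\infty$ be the unramified $\Z_p$-extension of $L$, and put $\cG=\Gal(L_\infty/K)$. His main conjecture \cite[Conjecture 5.1]{Ni} predicts an element $\zeta\in K_1(\mathcal Q^c(\cG))$ with
\begin{equation}\label{eq:nickel}
\partial(\zeta)=-C_{L_\infty/K}-U'_{L_\infty/K}+M_{L_\infty/K},
\qquad \Det(\zeta)=\tau_{L_\infty/K}.
\end{equation}
The term $C_{L_\infty/K}$ compares the norm coherent principal units with an additive lattice, the terms $U'_{L_\infty/K}$ and $M_{L_\infty/K}$ are elementary, and $\tau_{L_\infty/K}$ interpolates Galois Gauss sums. Nickel proved the conjecture for tame extensions, and in general over a maximal order \cite[Theorems 6.3 and 6.5]{Ni}. The wild cases treated in the literature at finite level include abelian extensions of $\Q_p$ \cite{Br,BB} and certain weakly ramified extensions \cite{BlC}.

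In this article we remove the tameness hypothesis. We also remove the two standing hypotheses of the subject, namely that $K$ has characteristic $0$ and that its residue field is finite. Without the first there is no logarithm, and the units have infinite rank. Without the second there may be no unramified $\Z_p$-extension, and a Gauss sum is no longer a number. So the statement has to be recast. Following Serre \cite{Se1}, we regard the units as an algebraic group over the residue field, and we replace their Iwasawa module by a Dieudonn\'e module.

Let $K$ be any complete discretely valued field with perfect residue field $k$ of characteristic $p$, and let $L/K$ be finite Galois with group $G$. Choose a normal basis generator $a$ so small that $\cL=\cO_K[G]a$ satisfies $\cL^2\subseteq\mathfrak p_K\cL$. Then $U^1_L/(1+\cL)$ is the group of points of a perfect unipotent group over $k$. Let $M_a$ be its Dieudonn\'e module. Let $\B$ be the $p$-adic completion of the skew Laurent series ring $W(k)((F^{-1}))$, and put $\B^{\ur}=\Z_p^{\ur}\otimes\B$ and $\B^c=\Q_p^c\otimes\B$. The ring $\B[G]$ takes the place of the completed localization of $\Lambda(\cG)$ at $(p)$, to which Nickel reduces his conjecture in \cite[\S 6.4]{Ni}. If $k$ is finite, then $K_1(\B^c)$ consists of Laurent series in the Frobenius. If $k$ is not algebraic over $\F_p$, it is the product of $\Z$ and the group of isocrystals of rank one over $k$.

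To each virtual character $\chi$ of $G$ with trivial determinant we attach three elements of $K_1(\B^c)$: a Galois Gauss sum $\tau_{L/K}(\chi)$, a norm resolvent $\cN(a|\chi)$, and a quotient of Euler factors $\sm(\chi)$. Our main result is the following.

\begin{thmintro}\label{thm:A}
For every such $L/K$ and $a$ there is a presentation
\[
0\longrightarrow\B^{\ur}[G]^n\xrightarrow{\ \Theta\ }\B^{\ur}[G]^n\longrightarrow\B^{\ur}\otimes_{W(k)[F^{\pm1}]}M_a\longrightarrow0
\]
such that, for all virtual characters $\chi$ with trivial determinant,
\[
\Det(\Theta)(\bar\chi)\cdot\tau_{L/K}(\chi)=u(\chi)\cdot\cN(a|\chi)\cdot\sm(\chi)\qquad\text{in }K_1(\B^c).
\]
Here $u(\chi)$ is a unit, that is, it comes from $K_1(\Z_p^c\otimes\B)$, and it depends only on the restriction of $\chi$ to the elements of order prime to $p$.
\end{thmintro}

The factor $u$ is the counterpart of the unramified term. The condition on the determinant makes the resolvent rational over $K$, and the Gauss sum independent of the additive character. The result is simplest when $K$ has characteristic $p$ and $G$ is a $p$-group. For $\chi$ of degree $0$ it then reads $\Det(\Theta)(\bar\chi)=\sm(\chi)/\tau_{L/K}(\chi)$. On the way we prove the conjecture in its original, unlocalized form.

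\begin{thmintro}\label{thm:B}
Let $p$ be odd and let $L/K$ be any finite Galois extension of $p$-adic fields. Then there is a unique $\zeta\in K_1(\mathcal Q^c(\cG))$ satisfying \eqref{eq:nickel}.
\end{thmintro}

The proof begins with $p$-adic fields. We construct a Mellin transform on Berger's $p$-adic differential equation and show that its determinant is an Iwasawa unit. This gives the required identity after a highly ramified cyclotomic twist. We remove the twist by analytic continuation along a Lubin--Tate character variety. Fields of characteristic $p$ are then reached by Deligne's theory of close fields, and infinite residue fields by specialization and Chebotarev's theorem.

Several ideas come from earlier work. The Mellin transform is an overconvergent form of Colmez's direct image under a local diffeomorphism \cite{Co}. The limit in \S\ref{ss:etale} is a form of Nakamura's conjectural definition of $\varepsilon$-isomorphisms by Colmez's convolution \cite{Na2}. Interpolation at highly ramified characters by means of the differential equation is due to Rodrigues Jacinto \cite{RJ}, and the passage from a representation to its differential equation is studied in \cite{Na1,IN}. Gauss sums over Lubin--Tate character varieties appear in \cite{ST,MSVW}. The $\ell$-adic epsilon factors over perfect residue fields were constructed by Yasuda \cite{Ya} and, in equal characteristic, also by Guignard \cite{Gu}. In \S\ref{sec:gauss} we adapt this construction.

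The plan of the article is as follows. In \S\ref{sec:alg} we collect what we need on $K_1$ of group rings and Dieudonn\'e rings. The terms of Theorem \ref{thm:A} are defined in \S\ref{sec:gauss} and \S\ref{sec:mc}. The Mellin transform is the subject of \S\ref{sec:mellin}. We prove Theorem \ref{thm:B} in \S\ref{sec:padic} and Theorem \ref{thm:A} in \S\ref{sec:general}.

\subsection*{Notation and conventions}
Unadorned tensor products are over $\Z_p$. A $p$-adic field is a finite extension of $\Q_p$, and $\Zb=W(\overline\F_p)$. We identify $\C$ with $\C_p$ and put $\zeta_n=e^{2\pi i/p^n}$. The Artin map sends uniformizers to the arithmetic Frobenius $\Fr$, and we use it to view Galois characters as characters of $K^\times$. We allow $L$ to be a Galois $K$-algebra with group $G$, so that $G_K\to G$ need not be surjective. Statements in \cite{Ni} are numbered as in the version of March 2018.

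\section{Algebraic preliminaries}\label{sec:alg}

\subsection{$p$-adic group rings}\label{ss:grouprings}
Let $G$ be a finite group and $R(G)$ its ring of virtual $\Q_p^c$-valued characters. Let $R^0(G)$ be the subgroup of characters with trivial determinant. Let $R^{00}(G)\subseteq R^0(G)$ consist of those which also vanish on all elements of order prime to $p$.

Let $\cO$ be the ring of integers of the unramified extension of $\Q_p$ of degree $2|G|\cdot|(\Z/|G|)^\times|$. Let $E\supseteq\cO$ be a $p$-adic field that splits all subgroups of $G$. We enlarge $E$ whenever convenient. For a commutative $\cO$-algebra $A$ we have the usual map
\[
\Det:K_1(A[G])\longrightarrow\Hom(R(G),(A\otimes_\cO\cO_E)^\times).
\]
If $A=\cO$ or $\Zb$, its image is open, hence closed, in the group of Galois equivariant homomorphisms. Indeed, the central units close to $1$ already have open image.

Let $(A,\mathfrak m)$ be a complete noetherian local ring, and let $A\{\{X\}\}$ be the $\mathfrak m$-adic completion of $A((X))$. Each unit $g$ of this ring is uniquely a product $cX^jg^+g^-$. Here $c\in A^\times$, $g^+\in1+XA[[X]]$, and $g^--1$ has coefficients in $\mathfrak m$ and involves only negative powers of $X$. We put $\lead(g)=cX^j$. This is a homomorphism, continuous for the weak topology. It extends to semilocal $A$, and to products of units and nonzero scalars.

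\begin{lemma}\label{lem:lead}
Let $A$ as above be a flat $\cO$-algebra and let $x\in K_1(A\{\{X\}\}[G])$. There are $y\in A[G]^\times$ and a homomorphism $j:R(G)\to\Z$ vanishing on $R^{00}(G)$ such that $\lead(\Det(x)(\chi))=\Det(y)(\chi)X^{j(\chi)}$.
\end{lemma}

\begin{proof}
Let $\mathfrak J$ be the ideal generated by the radical of $A[G]$. The quotient by $\mathfrak J$ is a product of matrix rings over $(A/\mathfrak m)((X))$. So $K_1$ is generated by $1+\mathfrak J$ and the elements $1-e+ge$, with $e\in\cO[G]$ an idempotent and $g\in A\{\{X\}\}^\times$. The latter have determinant $\chi\mapsto g^{\chi(e)}$, and $\chi(e)=0$ on $R^{00}(G)$. For $x\in1+\mathfrak J$, successive approximation modulo the powers of $\mathfrak J$ gives $x=x^-yx^+$ in $1+\mathfrak J$, where $y$ is constant and $x^\pm-1$ involves only positive, respectively negative, powers of $X$. Clearly $\lead(\Det(x^\pm)(\chi))=1$.
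\end{proof}

The next lemma is a variant of Taylor's fixed point theorem \cite{Ta,CPT}.

\begin{lemma}\label{lem:descent}
Let $\cO\subseteq R\subseteq S$ be complete discrete valuation rings with uniformizer $p$, and suppose that $S$ has a lift of Frobenius which preserves $R$. If $f\in\Det(S[G]^\times)$ has values in $R\otimes_\cO\cO_E$, then $f\in\Det(R[G]^\times)$.
\end{lemma}

\begin{proof}
Write $f=\Det(x)$. First let $G$ be a $p$-group. The image of $x$ in $S[G^{\mathrm{ab}}]$ lies in $R[G^{\mathrm{ab}}]^\times$. So we may assume that $x\in1+\mathcal A_S$, where $\mathcal A_S$ is the kernel of $S[G]\to S[G^{\mathrm{ab}}]$. By \cite[\S3]{CPT}, the group logarithm is an isomorphism from $\Det(1+\mathcal A_S)$ onto $p$ times the image of $\mathcal A_S$ in the free $S$-module on the conjugacy classes, and likewise for $R$. It is given by a formula in the values of $f$ and the lift of Frobenius. Hence the logarithm of $f$ has coefficients in $R$, and the claim follows. The case $G=C\times P$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$, follows by decomposing $\cO[C]$.

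Now let $G$ be arbitrary. The decomposition map is surjective, so the determinants of $x$ on the simple modular representations lie in $R/p$. After dividing by an element of $R[G]^\times$ we may therefore assume that $f\equiv1$ modulo the maximal ideal of $\cO_E$. By \cite[\S12.6]{Se3}, some integer $n$ prime to $p$ is a sum of virtual characters of $\cO$-lattices induced from subgroups $C\times P$. Frobenius reciprocity gives $f^n=\Det(y)$ with $y\in R[G]^\times$. As $f\equiv1$, we can take $y\equiv1$ modulo the radical. Then $y$ has an $n$-th root $z\equiv1$, and $f=\Det(z)$.
\end{proof}

\subsection{$K$-theory of Dieudonn\'e rings}\label{ss:dieudonne}
Let $k$ be a perfect field of characteristic $p$. Put $W=W(k)$ and $K_0=W[1/p]$, and let $\sigma$ be the Frobenius. In $\B=\B(k)$ we have $Fb=\sigma(b)F$. We write $\B_A=A\otimes\B$. The representations of $G$ define
\[
\Det:K_1(\B^c[G])\longrightarrow\Hom(R(G),K_1(\B^c)).
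\]
Since $\sigma(b)/b$ is a commutator, the group $(K_0\otimes E)^\times/(\sigma-1)$ of isocrystals of rank one maps to $K_1(\B_E)$. For $b\in(W\otimes\cO_E)^\times$ choose a unit $y\in W(\bar k)\otimes\cO_E$ with $\sigma(y)=by$, and put $\omega_b(g)=g(y)/y$. As is well known, $b\mapsto\omega_b$ identifies $(W\otimes\cO_E)^\times/(\sigma-1)$ with the group of continuous characters $G_k\to\cO_E^\times$.

Suppose that $k$ has $p^f$ elements, and put $\lambda=F^f$. Then $\B$ has centre $\Z_p\{\{\lambda^{-1}\}\}$, and $\B_W$ is a matrix algebra over $W\{\{\lambda^{-1}\}\}$. So the reduced norm $\Nrd$ is injective on $K_1(\B^c)$. We have $\Nrd(-F)=-\lambda$, and $\Nrd(b)$ is the norm of $b$ to $E$.

In general $k$ is the union of its subrings $R$ which are perfections of smooth $\F_p$-algebras. We call $k$ \emph{finitely generated} if it is the fraction field of such an $R$. In that case `for almost all $x$' means `for all closed points $x$ of a dense open subset of $\mathrm{Spec}\,R$'. Let $\B^\flat\subseteq\B$ consist of the elements whose reduction modulo each $p^N$ has all its coefficients in $W_N(R[1/s])$, for some $s\neq0$ depending on $N$. This ring is $p$-adically complete and contains $W[F^{\pm1}]$, and $\B^\flat/p$ is a skew field. Modulo a given $p^N$, each of its elements can be specialized to $\B(k(x))$ for almost all $x$. In particular, the norm $N_x(b)\in E^\times$ of the specialization of $b\in(K_0\otimes E)^\times$ is defined modulo $1+p^N\cO_E$ for almost all $x$. For units it is congruent to $\omega_b(\Fr_x)$.

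\begin{lemma}\label{lem:K1}
Let $k$ be finitely generated and infinite, and let $\Theta\in M_n(\B^\flat_{\cO_E})$ be invertible over $\B_E$. The class of $\Theta$ in $K_1(\B_E)$ can be written as $b(-F)^j$, and there is a constant $c$, such that the following holds for each $N\geq1$ and almost all $x$. If $\Theta_x$ is congruent modulo $p^{N+c}$ to the specialization of $\Theta$, then, with respect to the variable $\lambda^{-1}$,
\[
\lead(\Nrd\,\Theta_x)\in N_x(b)(-\lambda)^j(1+p^N\cO_E).
\]
\end{lemma}

\begin{proof}
Let $e$ be one of the $s$ primitive idempotents of $W\otimes\cO_E$. Then $\B^\flat_{\cO_E}$ is a matrix ring over $\B'=e\B^\flat_{\cO_E}e$, a noncommutative discrete valuation ring with central uniformizer $\pi_E$. So $\Theta$ is a product of elementary matrices over $\B'$, one diagonal matrix of powers of $\pi_E$, and a unit of $\B'$. By successive approximation this unit has the form $F^{sj}g^-b_0g^+$. Here $b_0$ is constant, $g^+-1$ involves only negative powers of $F$, and $g^--1$ is divisible by $\pi_E$ and involves only positive powers. Moreover, $1-e+eF^s$ differs from $-F$ by elementary matrices and a sign.

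The elements $g^\pm$ are commutators. Indeed, let $y\in k$ be transcendental. All $[y]^{1-p^i}-1$ with $i\neq0$ are units, so we can solve $[y]h[y]^{-1}=g^\pm h$ recursively, in powers of $F^{-1}$ and of $\pi_E$ respectively. This gives $b$ and $j$. The specializations of $g^\pm$ and of elementary matrices have $\lead\circ\Nrd=1$. If $p^c\Theta^{-1}$ is integral, an error modulo $p^{N+c}$ multiplies $\Theta_x$ by a matrix congruent to $1$ modulo $p^N$. The lemma follows.
\end{proof}

The following is not needed in the proofs. It shows what Theorem \ref{thm:A} says over large residue fields.

\begin{corollary}
If $k$ is not algebraic over $\F_p$, then $(b,j)\mapsto b(-F)^j$ is an isomorphism $(K_0\otimes E)^\times/(\sigma-1)\times\Z\simeq K_1(\B_E)$.
\end{corollary}

\begin{proof}
The factorization above works in $\B$ itself and gives surjectivity. Suppose that $b(-F)^j$ has trivial class. By Dieudonn\'e's determinant we may assume that $b$ is a unit, and $b(-F)^j$ is then a product of elementary matrices and commutators of units. Modulo $p^N$ we approximate these $F^{-1}$-adically by elements of $\B^\flat_{\cO_E}$, for a finitely generated subfield. Specializing and taking leading terms gives $j=0$ and $N_x(b)\equiv1$. So $\omega_b=1$ by Chebotarev's theorem.
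\end{proof}

\section{Galois Gauss sums}\label{sec:gauss}

\subsection{Finite residue fields}
Let $k$ be finite. We use the standard additive character $\psi_K$ in characteristic $0$, and the one defined by a nonzero differential in characteristic $p$. For a linear character $\chi$ with conductor exponent $n$ put
\[
\tau_K(\chi)=\sum_{u\in\cO_K^\times/U_K^n}\chi(u/c)\psi_K(u/c),
\]
where $c^{-1}\mathfrak p_K^n$ is the largest ideal on which $\psi_K$ is trivial. This extends to all virtual characters by additivity and inductivity in degree $0$. If $\chi$ has trivial determinant, then $\tau_K(\chi)$ does not depend on $\psi_K$. We write $\mathfrak a(\chi)$ for the exponent of the Artin conductor. By the formula for unramified twists \cite[Proposition 3.6]{Ni}, an unramified base change of degree $j$ raises $(-1)^{\mathfrak a(\chi)}\tau_K(\chi)$ to the power $j$. This is the Hasse--Davenport relation.

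\subsection{Models}\label{ss:models}
Let $k$ be arbitrary and $R\subseteq k$ as in \S\ref{ss:dieudonne}. Put $\mathbb W(R)=W(R)$ if $K$ has characteristic $0$, and $\mathbb W(R)=R[[t]]$ if $K=k((t))$. A \emph{model} of a finite separable extension $K'$ of $K$ is a ring $\mathbb W(R')[Z]/(e)$ whose base change to $\mathbb W(k)$ is $\cO_{K'}$. Here $R'/R$ is finite \'etale, and $e$ is an Eisenstein polynomial whose constant term is a unit times $p$, respectively $t$.

By Krasner's lemma, models exist once $R$ is large enough. After enlarging $R$ again, any embedding of such fields extends uniquely to the models. To see this, approximate the image of $Z$ by an element $z$ of the target model such that $e'(z)$ is a unit times a power of the uniformizer, and apply Hensel's lemma.

Thus $L/K$ descends to a finitely generated subfield of $k$. If $k$ is finitely generated, we obtain Galois algebras $L_x/K_x$ with group $G$ over local fields with residue field $k(x)$. For almost all $x$ they are independent of the model and have the same ramification filtration as $L/K$. We write $\chi_x$ for $\chi$ viewed as a character of $G_{K_x}$.

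\subsection{Perfect residue fields}

\begin{prop}\label{prop:gauss}
Let $k$ be finitely generated and $\chi\in R^0(G)$. There are an algebraic number $\alpha$ and a character $\omega$ of $G_k$ of finite order such that, for almost all $x$,
\[
(-1)^{\mathfrak a(\chi)}\tau_{K_x}(\chi_x)=\alpha^{[k(x):\F_p]}\omega(\Fr_x).
\]
\end{prop}

\begin{proof}
We prove this for all $\chi$, with additive characters defined on the model. Functions of the stated form are stable under taking products over the fibres of a finite \'etale cover. The product of $-1$ over such a fibre is $(-1)^{\deg}$ times a quadratic character. So by Brauer induction in degree $0$ we may assume that $\chi$ is linear. As $k$ is perfect, $G_K\to G_k$ has a section. Hence $\chi$ is an unramified twist of a character which cuts out a totally ramified cyclic extension $K'/K$, and by the twisting formula we may assume that it is such a character. Choose a uniformizer $\varpi$ which is a norm from the model of $K'$. Then $\chi_x(\varpi)=1$.

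Let $n=\mathfrak a(\chi)$. The norm from $K'$ induces an isogeny onto the perfect algebraic group $\cO_K^\times/U^n_K$ with kernel $\Gal(K'/K)$ \cite{Se1}. Over a finite residue field, the action of Frobenius on its fibres is the inverse of the reciprocity map \cite[XIII, \S5]{Se2}. This isogeny spreads out over a dense open subset of $\mathrm{Spec}\,R$, and so does the Artin--Schreier--Witt torsor which defines $\psi_K$. By the trace formula, $(-1)^n\tau_{K_x}(\chi_x)$ is therefore the trace of $\Fr_x$ on a virtual lisse $\ell$-adic sheaf $\mathcal F$ on a dense open subset, and the same holds over finite extensions of $k(x)$. By Hasse--Davenport, each $\Fr_x$ has a single virtual eigenvalue on $\mathcal F$. So $\mathcal F\otimes\mathcal F^\vee=1$, and $\mathcal F$ is a true sheaf of rank one. Such a sheaf is a constant twist of one of finite order \cite[1.3.4]{De2}.
\end{proof}

\begin{definition}
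Choose $b$ with $\omega_b=\omega$. The \emph{Galois Gauss sum} of $\chi\in R^0(G)$ is
\[
\tau_{L/K}(\chi)=\alpha b\,(-F)^{-\mathfrak a(\chi)}\in K_1(\B^c).
\]
\end{definition}

By Chebotarev's theorem this is well defined and multiplicative. By Hasse--Davenport it is compatible with extension of $k$, which defines it for every $k$. If $k$ is finite, its reduced norm is $\tau_K(\chi)\lambda^{-\mathfrak a(\chi)}$; compare \cite[Theorem 3.9]{Ni}.

\section{The main conjecture}\label{sec:mc}

\subsection{The cohomological term}
Let $a$ and $\cL$ be as in the introduction. Let $A_a$ be the perfect unipotent group whose points over a perfect field $k'\supseteq k$ are the principal units of $\cO_L\otimes_{\mathbb W(k)}\mathbb W(k')$ modulo $1+\cL\,\mathbb W(k')$. The functor $\Hom(-,\varinjlim W_N)$ is an exact anti-equivalence from perfect commutative unipotent algebraic groups to finitely generated $W[F^{\pm1}]$-modules killed by a power of $p$ (invert $F$ in \cite[V, \S1]{DG}). We let $M_a$ be the image of $A_a$, with $(gm)(y)=m(g^{-1}y)$.

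\begin{lemma}\label{lem:pres}
The kernel of any surjection $\B_\cO[G]^n\to\B_\cO\otimes_{W[F^{\pm1}]}M_a$ is free of rank $n$. The same holds with $\B^\flat$ in place of $\B$. If $k$ is finite, it also holds over the completion of $\cO[F]_{(p)}$, with $M_a$ viewed as a $\Z_p[F^{\pm1}]$-module.
\end{lemma}

\begin{proof}
Over $\bar k$, the multiplicative group is cohomologically trivial \cite[XIII, \S5]{Se2}. So is $1+\cL$, which has a complete filtration with quotients $\bar k[G]$. The multiplicative group modulo the principal units is an extension of a finitely generated group by a uniquely $p$-divisible one. Hence the Tate cohomology groups of $A_a(\bar k)$ are finite, and those of $M_a$ have finite length over $W$. They are killed by the base change to $\B_\cO$, which is exact on modules killed by a power of $p$. So the kernel $P$ is cohomologically trivial and has no $p$-torsion.

Let $G_p$ be a Sylow $p$-subgroup. Then $H_1(G_p,P/p)=0$, and $\B_\cO/p$ is simple artinian. So $P$ is projective over $\B_\cO[G_p]$, and hence over $\B_\cO[G]$. The indecomposable projective modules over this ring correspond to those over $\cO[G]$. So a projective module is determined by its class after inverting $p$, and $P$ is free. The other two cases are identical.
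\end{proof}

We thus obtain a presentation matrix $\Theta$. Its class in $K_1(\B^c[G])$ is unique up to the image of $K_1(\B_\cO[G])$.

\subsection{The resolvent and the correction term}
For $\chi\in R^0(G)$ put $(a|\chi)=\Det(\sum_gg(a)g^{-1})(\chi)$. In characteristic $0$ this lies in $(K\otimes E)^\times$, and $\cN(a|\chi)$ is its norm to $(K_0\otimes E)^\times$. In characteristic $p$ we use the reduction of $\chi$ and obtain a unit of $K\otimes\cO_E/\pi_E$. The factors of this ring correspond to those of $K_0\otimes E$. If $v_i$ are the valuations of the components of $(a|\chi)$, we put $\cN(a|\chi)=(p^{v_i})_i$. This is $1$ on $R^{00}(G)$.

Let $V_\chi$ be a representation with character $\chi$, and let $I$ be the inertia group. Choose a lattice $T$ in the dual of $V_\chi^I$, and write the Frobenius of $(W(\bar k)\otimes T)^{G_k}$ as $\beta\sigma$ with a matrix $\beta$. The \emph{correction term} is
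\[
\sm(\chi)=[1-p^{-1}\beta F]\cdot[1-(\beta F)^{-1}]^{-1}\in K_1(\B^c).
\]
It extends multiplicatively to $R(G)$. If $k$ has $q$ elements, then
\begin{equation}\label{eq:m}
\Nrd\,\sm(\chi)=\sm(\chi,\lambda):=\frac{\det(1-q^{-1}\lambda\Fr\mid V_\chi^I)}{\det(1-\lambda^{-1}\Fr^{-1}\mid V_\chi^I)},
\end{equation}
which is the determinant of Nickel's correction term.

\subsection{Statement}
For $\chi\in R^0(G)$ we put
\[
r_{L/K}(\chi)=\Det(\Theta)(\bar\chi)\,\tau_{L/K}(\chi)\,\cN(a|\chi)^{-1}\sm(\chi)^{-1}.
\]
Theorem \ref{thm:A} asserts that \emph{the values of $r_{L/K}$ are units, and its restriction to $R^{00}(G)$ is the determinant of an element of $K_1(\B^{\ur}[G])$.}

Replacing $a$ by another generator of $\cL$ multiplies $\cN(a|\cdot)$ by the determinant of an invertible matrix over $W[G]$. So the assertion depends only on $\cL$, and we may assume that $a$ lies in a model. All terms commute with extension of $k$. It therefore suffices to treat finitely generated $k$.

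\section{Mellin transforms}\label{sec:mellin}

\subsection{Iwasawa cohomology}
Write $\Z_p^\times=\Delta\times\Gamma$ with $\Gamma=1+p^\nu\Z_p$, where $\nu=1$ for odd $p$ and $\nu=2$ for $p=2$. Let $\sigma_a$ be the cyclotomic automorphism attached to $a\in\Z_p^\times$, and put
\[
\ell(a)=p^{-\nu}\log a,\qquad\gamma_m=\sigma_{\exp(p^m)},\qquad X=\gamma_\nu-1.
\]
Let $\cR$ be the Robba ring over $E$ in the variable $\pi$, and $t=\log(1+\pi)$. Let $\cR^+$ be the ring of functions on the open unit disc, in the variable $X$ or $\pi$. Its units are the units of $\cO_E[[X]][1/p]$. It contains $\nabla=p^{-\nu}\log(1+X)$.

For a $(\varphi,\Z_p^\times)$-module $D$, let $C(D)$ be the complex of derived $\Delta$-coinvariants of $\psi-1:D\to D$, in degrees $1$ and $2$. Let $\cD(D)$ be its inverse determinant, which generically is the top exterior power of $H^1$. For the \'etale module of a lattice $T$, this complex computes the Iwasawa cohomology of $T$ along the cyclotomic $\Z_p$-extension \cite{CC}, and we write $\cD(T)$. We use the following results of \cite[\S4.4]{KPX}. Over $\cR$, and in affinoid families, $C(D)$ is perfect over $\cR^+$ and commutes with base change. Its fibres compute the cohomology of the twists of $D$, which satisfies Tate duality and the Euler characteristic formula. For $D=D_{\mathrm{rig}}(V)$ it is the base change of Iwasawa cohomology.

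Let $V$ be a potentially crystalline representation of $G_{\Q_p}$ over $E$ of dimension $d$. Let $h_i$ be its Hodge--Tate weights, where $\Q_p(1)$ has weight $1$, and put $h=\sum h_i$. Let $D=D_{\mathrm{rig}}(V)$, and let $N\subseteq D[1/t]$ be Berger's differential equation \cite{Be1,Be2}. It depends only on $D_{\mathrm{pst}}(V)$ without its filtration. It is stable under $\partial=t^{-1}\nabla$, and it becomes trivial over a finite extension of $\cR$, so that $\partial$ has finite-dimensional kernel and cokernel. For large $n$ the completions of $N$ and $D$ at $\zeta_n-1$ are
\begin{equation}\label{eq:dif}
\Q_p(\zeta_n)[[t]]\otimes D_\dR(V)\quad\text{and}\quad\Fil^0\big(\Q_p(\zeta_n)((t))\otimes D_\dR(V)\big).
\end{equation}
We write $\ev_n$ for the constant term, so that $\ev_{n+1}\varphi=\ev_n$.

Let $v$ be a basis of $\det V$. Then $\det D$ has a basis $b=wv$ with $w\in(\Zb\otimes\cO_E)^\times$, and
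\[
\varphi(b)=\alpha b,\qquad\sigma_a(b)=a^h\omega(a)b,
\]
where $\alpha\in\cO_E^\times$ and $\omega$ has finite order. The element $t^{-h}b$ is a horizontal basis of $\det N$. We write $N(\kappa)$ for $N$ with $\varphi$ multiplied by a scalar $\kappa$.

\subsection{The transform}
We write $N^I$ for the sections of $N$ over $v_p(\pi)\in I$. Fix a small $r>0$ such that $t$ has no zero on the circle $v_p(\pi)=r$. Put $I=[r/p,r]$ and $J=\{r/p\}$. Let $i_m(y)=(1+\pi)\varphi^m(y)$ and $\epsilon=p^m$. Then
\[
(\gamma_m-1)\circ i_m=i_m\circ\pi_m,\qquad\text{where }\pi_m:=(1+\pi)^{(e^\epsilon-1)/\epsilon}\gamma_m-1.
\]
The operators $t$ and $\partial$ are bounded on the Banach space $N^I$. So for large $m$ the series
\[
Q_m=\sum_{j\geq0}\frac{t^j}{j!}\Big(\frac{\log(1+\epsilon\partial)}{\epsilon}-\partial\Big)^j
\]
converges on $N^I$ and on its boundary circles. It tends to $1$ as $m\to\infty$, and it is congruent to $1$ modulo $t$.

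\begin{lemma}\label{lem:Q}
For large $m$ we have
\[
Q_m\pi_m=\pi Q_m,\qquad Q_m(1+\epsilon\partial)=e^{\epsilon\partial}Q_m,\qquad Q_m\varphi=\varphi Q_{m+1}.
\]
\end{lemma}

\begin{proof}
The last identity follows from $\varphi t=pt\varphi$ and $\partial\varphi=p\varphi\partial$. We have $\gamma_m=e^{\epsilon t\partial}$ and $\partial(1+\pi)=(1+\pi)(\partial+1)$. So after cancelling a factor $1+\pi$, the first two are identities between convergent series $\sum a_{ij}t^i\partial^j$. They may be checked on the formal exponential $e^{yt}$, with $1+\pi=e^t$. Now $Q_me^{yt}=e^{t\log(1+\epsilon y)/\epsilon}$, and $(1+\pi_m)e^{yt}=e^{y't}$ with $1+\epsilon y'=e^\epsilon(1+\epsilon y)$. Both identities follow.
\end{proof}

Each $x\in N^{(0,r/p]}$ can be written as $x=\varphi\psi(x)+\sum_a\sigma_ai_m(y_a)$, where $a$ runs through representatives of $(\Z/p^m)^\times$ and $y_a\in N^{(0,r]}$. We put
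\begin{equation}\label{eq:mel}
\Mel(x)=\sum_a(1+\pi)^{\ell(a)}\varphi^{m-\nu}(Q_my_a)\in N^{I/p^{m-\nu}}.
\end{equation}
By the first identity of Lemma \ref{lem:Q} this does not depend on the representatives. By the third, and since $i_{m+1}=i_m\varphi$, the expressions for $m$ and $m+1$ agree on their common circle. So they glue to a section of $N$ over a fixed annulus. We have $\Mel\circ\varphi=0$ and $\Mel(\sigma_ax)=(1+\pi)^{\ell(a)}\Mel(x)$. As $\psi$ improves convergence, $C(N)$ can be computed with $N^{(0,r]}$. We obtain a map $\Mel:C(N)\to N[-1]$, which is $\cR^+$-linear if we identify $X$ with $\pi$.

Let $\eta$ be a character of $\Gamma=\Z_p^\times/\Delta$ of conductor $p^n$. Choose $c=c_\eta\in\Z_p^\times$ with $\eta(\sigma_a)=\zeta_{n-\nu}^{c\ell(a)}$. We put
\[
x(\eta)=p^{-n}\sum_{a\in(\Z/p^n)^\times}\eta(\sigma_a)^{-1}\sigma_a\ev_n(x)\in\Q_p^c\otimes_ED_\dR(V).
\]

\begin{lemma}\label{lem:value}
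For large $n$ we have $x(\eta)=p^{-n}\tau_{\Q_p}(\eta)\,\sigma_c\,\ev_{n-\nu}(\Mel\,x)$.
\end{lemma}

\begin{proof}
Let $v_p(\zeta_{n_1}-1)\in I$ and put $m=n-n_1\geq n_1$. Both sides vanish on the image of $\varphi$ and transform by $\eta$ under $\Z_p^\times$. So we may take $x=i_m(y)$. Then $p^nx(\eta)=\sum_a\eta(\sigma_a)^{-1}\zeta_n^a\,\sigma_a\ev_{n_1}(y)$. The last factor is constant on the cosets of $1+p^m\Z_p$. The sum of $\eta(\sigma_a)^{-1}\zeta_n^a$ over such a coset vanishes unless $a\equiv c\bmod p^{n_1}$. So the total is $\tau_{\Q_p}(\eta)\sigma_c\ev_{n_1}(y)$. Finally, $\ev_{n_1}(y)=\ev_{n-\nu}(\varphi^{m-\nu}Q_my)$, because $Q_m\equiv1\bmod t$.
\end{proof}

\subsection{The determinant of the transform}

\begin{lemma}\label{lem:iso}
There is an annulus $0<v_p(\pi)\leq r_1$, independent of $\kappa$, over which $\Mel:C(N(\kappa))\to N[-1]$ is a quasi-isomorphism.
\end{lemma}

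\begin{proof}
We check this on the fibre at a point $\xi$. For large $m$, $\gamma_m$ is close to $1$ on $N^J$ and on the corresponding space for the Tate dual of $N$. So for $\xi$ near the boundary $X-\xi$ is invertible on both spaces. This condition does not involve $\kappa$. An eigenvector of $\psi$ extends to $J$. Hence $H^0$ of the fibre vanishes, and by duality so does $H^2$. Thus $H^1$ has dimension $d$, and it suffices to prove surjectivity.

We claim that $N^J=(1-\varphi)N^I+N^{(0,r/p]}$. In a basis of $N^{(0,r]}$, the series on $J$ with exponents $\geq j$ lie in $N^I$, and those with exponents $<j$ lie in $N^{(0,r/p]}$. For large $j$ the map $\varphi$ from the first space to $N^J$ has norm less than $1$. This proves the claim.

Let $y\in N^{(0,r/p]}$ with $\psi y=0$. Applying the claim to $(X-\xi)^{-1}y$ gives
\[
y=(1-\varphi)x+(X-\xi)y'\quad\text{on }J,
\]
with $x\in N^I$ and $y'\in N^{(0,r/p]}$. This equation extends $x$ to $(0,r]$. It gives $(\psi-1)x=-(X-\xi)\psi y'$. So $x$ defines a class in the fibre, and $\Mel(x)(\xi)=\Mel(y)(\xi)$. These values span the fibre of $N$. Indeed, \eqref{eq:mel} defines a continuous surjection $N^{I/p^m}\to N^{I/p^{m-\nu}}$ which factors through $1-\varphi\psi$, and $N^{(0,r/p]}$ is dense in its source.
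\end{proof}

\begin{prop}\label{prop:unit}
The determinant of $\Mel$ sends a basis of $\cD(N)$ to $\Phi\cdot t^{-h}b$, where $\Phi$ is a unit of $\cR^+$.
\end{prop}

\begin{proof}
Fix a closed disc whose boundary circle lies in the annulus of Lemma \ref{lem:iso}. A unit on the circle is uniquely the product of a unit on the disc and a \emph{polar part} $\pi^i(1+\sum_{j>0}a_j\pi^{-j})$ which has no zero on or outside the circle. Let $P_\kappa$ be the polar part of the function $\Phi$ attached to $N(\kappa)$. It is independent of the basis, and we must show that $P_1=1$.

Let $\kappa$ vary over the annulus $|v_p(\kappa)|\leq B$. After a finite extension of $E$, line bundles on the product of a closed annulus and a closed disc are trivial \cite[\S3]{vdP}. So we can choose a basis of $\cD(N(\kappa))$ in the family. By Lemma \ref{lem:iso}, $\Phi(\kappa,\pi)$ is then a unit on the product of the annulus and the circle. Such a unit is a monomial times $1+g$ with $\|g\|<1$. For fixed $\kappa$ it follows that $\Phi(\kappa,\pi)/\Phi(1,\pi)$ is a constant times $1+O(p^{B-|v_p(\kappa)|})$. Letting $B\to\infty$ gives $P_\kappa=P_1$.

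Put $j=|\Delta|$ and $u=\exp(jp^\nu)$. We have $\psi\partial=p\partial\psi$ and $\partial\sigma_a=a\sigma_a\partial$. So $\partial^j$ maps $C(N)$ to $C(N(p^j))$, and it is semilinear for $1+X\mapsto u(1+X)$. Its cone is built from two complexes of the form $[H\to H]$ with $H$ of finite dimension. So it sends a basis of $\cD(N)$ to a basis of $\cD(N(p^j))$.

Now $\partial i_m=i_m(1+\epsilon\partial)$. By Lemma \ref{lem:Q}, $\Mel(\partial^jx)$ is therefore obtained from \eqref{eq:mel} by replacing $1+\pi$ with $u(1+\pi)$ and $Q_my_a$ with $e^{j\epsilon\partial}Q_my_a$. This is a semilinear automorphism of $N^{I/p^{m-\nu}}$ whose determinant fixes the horizontal section $t^{-h}b$. Hence $P_1(u(1+\pi)-1)=u^iP_1(\pi)$. Expanding in powers of $(1+\pi)^{-1}$ we find $P_1=(1+\pi)^i$, since $u$ has infinite order. But $P_1$ has neither a zero nor a pole at $\pi=-1$. So $i=0$.
\end{proof}

\subsection{An integral description}\label{ss:etale}
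Let $A$ be a commutative complete noetherian semilocal ring with finite residue fields of characteristic $p$, or the group ring of $G$ over such a ring. Let $T$ be a free $A$-module with a continuous action of $G_{\Q_p}$. Let $e=(e_i)$ be a basis over $A\{\{\pi\}\}$ of its \'etale module $D(T)$. We view $D(T)^{\psi=0}$ as a module over $A\{\{X\}\}$.

Modulo any power of the radical of $A$, the operator $\pi_m-\pi$ raises the $\pi$-adic valuation by an amount which tends to infinity with $m$. So the map
\begin{equation}\label{eq:perturb}
\sum f_i(\pi)e_i\longmapsto\sum f_i(\pi_m)e_i
\end{equation}
tends to the identity, and it is bijective for large $m$. It follows that $i_m(e)$ is a basis of $(D(T)^{\psi=0})_\Delta$ over $A\{\{X\}\}$. The complex $C(D(T))$ is perfect over $A[[X]]$ and commutes with base change \cite[1.6.5]{FK}. The map $1-\varphi\psi$ induces a quasi-isomorphism
\begin{equation}\label{eq:qis}
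A\{\{X\}\}\otimes^{\mathbb L}_{A[[X]]}C(D(T))\simeq(D(T)^{\psi=0})_\Delta[-1].
\end{equation}
For modules of finite length this is proved in \cite[\S VI.1]{Co}, and the general case follows by Nakayama's lemma; see also \cite{Na2}.

Now let $A$ be commutative. Choose bases $z$ of $\cD(T)$ and $v$ of $\det T$. Define units $u_m\in A\{\{X\}\}$ and $\varrho\in(\Zb\widehat\otimes A)\{\{\pi\}\}$ by
\[
z\longmapsto u_m\cdot{\textstyle\bigwedge}\,i_m(e_i),\qquad{\textstyle\bigwedge}\,e_i=\varrho\,v.
\]

\begin{lemma}\label{lem:limit}
With $X=\pi$, the limit $\cU=\lim_mu_m\varphi^{m-\nu}(\varrho)$ exists in the weak topology. It is a unit, it is independent of $e$, and it commutes with base change.
\end{lemma}

\begin{proof}
Let $e'=Pe$ be another basis. By \eqref{eq:perturb} we have $i_m(e')=P_m(\gamma_m-1)\,i_m(e)$ with matrices $P_m\to P$, and $\gamma_m-1=\varphi^{m-\nu}(X)$. So the $m$-th terms for $e'$ and $e$ have quotient $\varphi^{m-\nu}(\det P/\det P_m)$, which tends to $1$. For $e'=\varphi(e)$ this is the quotient of two successive terms for $e$.
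\end{proof}

We write $\cU_0\in\Zb\widehat\otimes A$ for the coefficient of $X^0$. If $A=\cO_E$, we map the coefficients to $\C_p$ by multiplication. In that case we can choose $e$ with $\bigwedge e_i=b$, so that
\begin{equation}\label{eq:U}
\cU=w\cdot\lim_m\alpha^{m-\nu}u_m.
\end{equation}
This shows that twisting $T$ by $\eta^{-1}$ replaces $1+X$ by $\eta(\gamma_\nu)(1+X)$ in $\cU$.

\subsection{Highly ramified twists}
From now on we assume that $h_i\leq1$ for all $i$. Let $T$ be a lattice in $V$. Suppose that $H^0(\Q_p,V)=H^2(\Q_p,V)=0$ and that
\begin{equation}\label{eq:exp}
0\to D_\dR(V)/\Fil^0\xrightarrow{\exp}H^1(\Q_p,V)\xrightarrow{\exp^*}\Fil^0D_\dR(V)\to0
\end{equation}
is exact. Taking determinants, applying the comparison isomorphism, multiplying by $t^h$ and reducing modulo $t$, we obtain an injection $\vartheta:\det H^1(\Q_p,V)\to\C_p\cdot v$. We put
\[
\mathbf e(V)=\frac{\vartheta(z|_{X=0})}{\cU_0\,v}.
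\]
This does not depend on $z$ or $v$. In the sequel $\pm$ denotes a sign which depends only on $d$ and on the number of weights equal to $1$, multiplicatively in these numbers.

\begin{theorem}\label{thm:twist}
\begin{enumerate}
\item The series $\cU$ is an invertible power series. The number $\mathbf e(V)$ is independent of $T$ and multiplicative in direct sums.
\item There is an $n_0$, depending only on $N$ up to scaling $\varphi$, such that for every $\eta$ of conductor $p^n$ with $n\geq n_0$ the number $\mathbf e(V\otimes\eta^{-1})$ is defined and equals
\[
\pm\frac{p^{n(h-d)}\,\tau_{\Q_p}(\eta)^d\,\omega(c_\eta)\,\alpha^{\nu-n}}{\prod_{h_i<0}(-h_i)!}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $s$ be the number of weights equal to $1$, and put $D^+=D+N$. By \eqref{eq:dif}, the quotients $D^+/D$ and $D^+/N$ are successive extensions of modules with fibres $t^j\Q_p(\zeta_n)\otimes E$. For $D^+/D$ the exponent $j=0$ occurs $s$ times. For $D^+/N$ the exponents are $h_i,\dots,-1$ for each negative $h_i$. On such a module $\psi$ is given by normalized traces, so its complex $C$ is $\cR^+/(\nabla-j)$ in degree $1$. Hence, as in \cite{Na1},
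\[
z=P(\nabla)z_N,\qquad P(y)=y^s\prod_{h_i<0}\ \prod_{j=h_i}^{-1}(y-j)^{-1},
\]
for a basis $z_N$ of $\cD(N)$. So $\det\Mel$ sends $z$ to $P(t/p^\nu)t^{-h}\Phi\,b$, with $\Phi$ as in Proposition \ref{prop:unit}.

(1) Choose an overconvergent basis $e$ with $\bigwedge e_i=b$. Decrease $r$, which does not change $\Mel$ near the boundary, so that $e$ and $D(T)^{\psi=1}$ converge on the circle $v_p(\pi)=r$ (see \cite{CC}). On this circle $D=N$, and $\pi_m\to\pi$ in operator norm. So for large $m$ the map \eqref{eq:perturb} is bijective there, and also on the closed submodule of series with integral coefficients. Hence the expansions of $d$ independent elements of $H^1(C(D(T)))$ in the basis $i_m(e)$ converge on the circle $C_m$ given by $v_p(\pi)=r/p^{m-\nu}$. Their exterior product differs from $z$ by a quotient of Iwasawa functions, so $u_m$ converges on $C_m$ too.

Since $\Mel(i_me_i)=\varphi^{m-\nu}(Q_me_i)$ and $Q_m\to1$, we obtain
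\[
P(t/p^\nu)t^{-h}\Phi=\alpha^{m-\nu}u_m(1+o(1))\quad\text{uniformly on }C_m.
\]
The function $P$ has degree $h$, we have $|t|\to\infty$ on $C_m$, and $\Phi$ is bounded. So the norm of $\alpha^{m-\nu}u_m-p^{-\nu h}\Phi$ on $C_m$ tends to $0$, and so does each of its Laurent coefficients. By \eqref{eq:U},
\begin{equation}\label{eq:UPhi}
\cU=p^{-\nu h}w\,\Phi.
\end{equation}
The right-hand side does not involve the lattice and is multiplicative. This proves (1).

(2) Return to the original $r$, and take $n$ so large that Lemmas \ref{lem:value} and \ref{lem:iso} apply at $\xi=\eta(\gamma_\nu)-1$. This condition is insensitive to scaling $\varphi$. Locally at $\xi$ the complex $C(N)=C(D^+)$ is a free module of rank $d$ in degree $1$, and $x\mapsto x(\eta)$ identifies its fibre with $D_\dR(V\otimes\eta^{-1})$. The complex $C(D)$ is the submodule defined by $x(\eta)\in\Fil^0$. Choose a basis $x_1,\dots,x_d$ such that the $x_i(\eta)$ with $i>s$ span $\Fil^0$. Then $\nabla x_1,\dots,\nabla x_s,x_{s+1},\dots,x_d$ is a basis for $C(D)$.

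We use two reciprocity laws, which hold up to universal signs. The class of $\nabla x$ in $H^1(\Q_p,V\otimes\eta^{-1})$ is $\exp(x(\eta))$ \cite[Theorem 3.10]{Na1}. The dual exponential of the class of $x\in D^{\psi=1}$ is $x(\eta)$ \cite[Th\'eor\`eme IV.2.1]{CC}. So \eqref{eq:exp} is exact for the twist, and its determinant sends $\nabla^s\bigwedge x_i$ to $\pm\bigwedge x_i(\eta)$. Finally,
\[
\sigma_c\ev_{n-\nu}(\Phi t^{-h}b)=\Phi(\xi)\,\omega(c)\,(p^h\alpha^{-1})^{n-\nu}\,t^{-h}wv.
\]
Combining this with Lemma \ref{lem:value} and \eqref{eq:UPhi} gives the formula.
\end{proof}

Let $\chi$ be an Artin character of $G_{\Q_p}$ without trivial constituent. For $V=V_\chi^\vee(1)$ all weights are $1$ and $\mathbf e(V)$ is defined. With the sign $\pm$ of the theorem we put
\[
\mathbf f(\chi)=\pm\frac{\mathbf e(V_\chi^\vee(1))\,\sm(\chi,1)}{\tau_{\Q_p}(\chi)\det\nolimits_\chi(p)^\nu}.
\]

\begin{corollary}\label{cor:twist}
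Let $\chi$ be an Artin character of $G_{\Q_p}$. If the conductor of $\eta$ is large enough, then $\mathbf f(\chi\rho\eta)=1$ for all unramified characters $\rho$ of finite order.
\end{corollary}

\begin{proof}
For $V=V_\chi^\vee(1)$ we have $\omega(c)=\det_\chi(c)$ and $\alpha=\det_\chi(p)$. For large $n$ we have $\sm(\chi\eta,1)=1$, and $\tau_{\Q_p}(\chi\eta)=\tau_{\Q_p}(\eta)^{\chi(1)}\det_\chi(c_\eta p^{-n})$ by \cite[Lemme 4.16]{De1}. None of the bounds on $n$ changes under unramified twists. As $\eta(p)=1$, the claim is Theorem \ref{thm:twist}(2).
\end{proof}

\section{The case of $p$-adic fields}\label{sec:padic}

\subsection{Linear characters}
Let $K$ be a $p$-adic field of degree $d$ whose residue field has $q=p^f$ elements. We write $\ind$ for induction from $G_K$ to $G_{\Q_p}$, and we assume that $E$ contains all conjugates of $K$.

\begin{prop}\label{prop:linear}
For every nontrivial character $\chi:G_K\to E^\times$ of finite order we have $\mathbf f(\ind\chi)=1$.
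\end{prop}

\begin{proof}
\emph{Step 1: a curve of characters.} Let $\mathcal F$ be a Lubin--Tate group for a uniformizer $\varpi$. Let $(\omega_n)$ generate its Tate module, and let $\kappa:G_K\to\cO_K^\times$ be its character. Choose a finite unramified $K'/K$ such that $\chi$ factors through
\[
\mathcal H=\Gal(K'(\omega_n:n\geq1)/K)=\Gal(K'/K)\times\cO_K^\times.
\]
By \cite{ST}, the locally $K$-analytic characters of $\mathcal H$ form a rigid analytic group whose components become open discs over $\C_p$. Moreover, there is a period $\Omega$ such that each function on the open unit disc has the form $\int_{\cO_K}\exp(a\Omega\log_{\mathcal F}Z)\,d\mu(a)$ for a locally $K$-analytic distribution $\mu$. The value of the integrand at $\omega_n$ is $\psi_K(c_0a/\varpi^n)$, for a fixed generator $c_0$ of the inverse different.

Fix $\eta$ of very large conductor and put $\tilde\eta=\eta\circ N_{K/\Q_p}\circ\kappa$, where $\eta$ is viewed as the character $a\mapsto\eta(\sigma_a)$. This is an unramified twist of $\eta|_{G_K}$. It kills the torsion of $\mathcal H$, so it lies in the identity component. Choose an affinoid subgroup $\fY^0$, a closed disc over $\C_p$, which contains $\tilde\eta$ and some power $\kappa^{s_0}$ with $s_0>0$. Put $\fY=\chi\fY^0$ and $\chi_i=\chi\tilde\eta^i$. By Corollary \ref{cor:twist},
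\begin{equation}\label{eq:12}
\mathbf f(\ind\chi_1)=\mathbf f(\ind\chi_2)=1.
\end{equation}
For $\delta\in\fY$ put $V_\delta=\ind\delta^{-1}(1)$. These representations are the specializations of one over $A=\cO_E[[\mathcal H]]$. We choose $z$ and $v$ over $A$. Then $\cU_0$ is an analytic function on $\fY_{\C_p}$.

\emph{Step 2: one class from units.} Let $y$ be a norm coherent sequence of principal units in the fields $K'(\omega_n)$. It defines a class in $H^1(K,\delta^{-1}(1))$ over $\fY$. Its Coleman series $g$ satisfies $g^{\Fr^{-n}}(\omega_n)=y_n$, and the product of its translates by $\mathcal F[\varpi]$ is $g^{\Fr}\circ[\varpi]$ \cite{Cm}. Let $\mu$ be the distribution attached to $\sum_j\chi(\varpi)^{-j}\log g^{\Fr^j}$, where $j$ runs modulo $[K':K]$. Put $\Col(\delta)=\int_{\cO_K^\times}\delta\,d\mu$, where $\cO_K^\times$ is viewed inside $\mathcal H$. This is analytic on $\fY_{\C_p}$.

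Let $\partial_{\mathcal F}$ be the invariant derivation. If $\chi'\in\fY$ has finite order and conductor exponent $n\geq1$, and $s\geq0$, then summing under the integral sign gives
\begin{multline}\label{eq:col}
\sum_{\gamma\in\Gal(K'(\omega_n)/K)}\chi'(\gamma)^{-1}\gamma\big((\partial_{\mathcal F}^s\log g^{\Fr^{-n}})(\omega_n)\big)\\
=\Omega^s\chi'(c_0)^{-1}\tau_K(\chi')\,\Col(\chi'\kappa^s).
\end{multline}
If $\chi'\neq1$ is unramified, the same holds for $n=1$ and $s=0$ with the right-hand side divided by $\sm(\chi',1)$. Indeed, the left-hand side is then $\chi(\varpi)^{-1}((q-1)\mu(\varpi\cO_K)-\mu(\cO_K^\times))$, and the norm relation gives $q\mu(\varpi\cO_K)=\chi(\varpi)\mu(\cO_K)$.

For $s=0$ the left-hand side of \eqref{eq:col} is the resolvent of $\log y_n$. For $s\geq1$, Kato's explicit reciprocity law \cite[Theorem II.2.1.7]{Ka} says that it is, up to sign, $(s-1)!\,\varpi^{ns}$ times the dual exponential of the class of $y$ at $\delta=\chi'\kappa^s$. Here $\Fil^0$ is trivialized by the $s$-th power of the invariant differential. By class field theory, $\mathcal H$ acts trivially on the principal units modulo universal norms. So we can choose $y$ with $\Col(\chi_i)\neq0$ for $i=0,1,2$.

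\emph{Step 3: $d-1$ classes from Sen theory.} Let $\iota:K\to E$ be an embedding other than the inclusion. All $\delta\in\fY$ have Sen weight $0$ at $\iota$. By Sen theory in families \cite[\S4.1]{BeC}, the module $(\C_p\widehat\otimes_{K,\iota}\cO(\fY)(\delta^{-1}))^{G_K}$ is therefore invertible and commutes with specialization. Choose a section which does not vanish at $\chi_0,\chi_1,\chi_2$. An extension of $\iota$ to $\C_p$ turns it into an analytic function $P_\iota$ on $\fY_{\C_p}$. The connecting map of
\[
0\to\Q_p(1)\to(B^+_{\mathrm{cris}})^{\varphi=p}\to\C_p\to0
\]
turns it into a class $y_\iota\in H^1(K,\cO(\fY)(\delta^{-1})(1))$. At a de Rham point $\delta$, this class is the Bloch--Kato exponential of the element in the $\iota$-component of $D_\dR$ whose period, multiplied by $t$, reduces to $P_\iota(\delta)$.

\emph{Step 4: continuation.} Write $y\wedge\bigwedge_\iota y_\iota=H\cdot z|_{X=0}$. The function $H$ is meromorphic on $\fY$ and regular where $H^0$ and $H^2$ vanish. It is nonzero at $\chi_0,\chi_1,\chi_2$, because the logarithms of our $d$ classes form a triangular matrix there with nonzero diagonal. Consider the meromorphic function
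\[
\Psi=\frac{\Col\cdot\prod_\iota P_\iota}{H\cdot\cU_0}
\]
on the closed disc $\fY_{\C_p}$. Steps 2 and 3 give, with a constant $c_1\neq0$,
\begin{equation}\label{eq:s0}
\mathbf e(V_{\chi_i})\,\sm(\chi_i,1)=c_1\chi_i(c_0)^{-1}\tau_K(\chi_i)\Psi(\chi_i)\qquad(i=0,1,2).
\end{equation}

Now let $\delta=\chi_1\kappa^s$, where $s>0$ is a multiple of $s_0$. The weights of $V_\delta$ are $1-s,1,\dots,1$. The differential equation of $V_\delta\otimes\eta$ is that of $V_\chi$ with $\varphi$ scaled, because $\kappa$ is crystalline. So Theorem \ref{thm:twist}(2) applies for all $s$ at once. It gives $\mathbf e(V_\delta)=c_2c_3^s/(s-1)!$, as $h$ and $\det V_\delta$ depend additively and multiplicatively on $s$. On the other hand, Steps 2 and 3 give $\mathbf e(V_\delta)=c_4c_5^s\Psi(\delta)/(s-1)!$ whenever $H(\delta)\neq0$. All $c_j$ are nonzero and independent of $s$.

So $\Psi(\delta\kappa^{s_0})/\Psi(\delta)$ takes one value at infinitely many points, and it is constant. Hence $\Psi(\delta\tilde\eta)/\Psi(\delta)$ is invariant under translation by $\kappa^{s_0}$. This character has infinite order, so the quotient is constant as well. We conclude that $\Psi(\chi_0)\Psi(\chi_2)=\Psi(\chi_1)^2$.

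The factor $\sm$ is inductive. The quotients $\tau_{\Q_p}(\ind\chi_i)/\tau_K(\chi_i)$ and $\det_{\ind\chi_i}(p)/\chi_i(p)$ are independent of $i$. So by \eqref{eq:s0} the numbers $\mathbf f(\ind\chi_i)$ satisfy the same relation as the $\Psi(\chi_i)$, and \eqref{eq:12} finishes the proof.
\end{proof}

\subsection{The unramified tower}
Let $\Gamma'$ be the Galois group of the unramified $\Z_p$-extension $\bigcup_n\Q_{p,n}$ of $\Q_p$, and let $Y\in\Gamma'$ be the Frobenius. Put $\Lambda'=\Z_p[[\Gamma']]$ and $\breve\Lambda'=\Zb[[\Gamma']]$. Let $L/K$ be a Galois algebra with group $G$. Let $G_K$ act on $\Lambda'[G]$ by right multiplication with the inverse of its image in $G\times\Gamma'$, and put $T=\ind\Lambda'[G](1)$.

The complex $C(D(T))$ is perfect over $\Lambda'[G][[X]]$. The group $K_0$ of this ring embeds in $R(G)$. So by the Euler characteristic formula the complex can be represented by based free modules, and we fix such a representative. Setting $X=0$ gives one for $R\Gamma(\Q_p,T)$. Here $H^2$ is $\Lambda'$-torsion, and $H^1$ is the inverse limit of the principal units of $L\otimes\Q_{p,n}$. The logarithm, followed by the resolvents $y\mapsto\sum_g\hat\iota g(y)g^{-1}$ at lifts $\hat\iota$ of the embeddings of $K$, identifies $\breve\Lambda'[1/p]\otimes_{\Lambda'}H^1$ with $\breve\Lambda'[1/p][G]^d$. This is shown in \cite[\S\S4.4--4.5]{Ni}, by arguments valid for all $p$. The resulting determinant of the based complex is a homomorphism $\Xi$ on $R(G)$, whose values are quotients of power series in $Y-1$.

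\begin{theorem}\label{thm:padic}
For every prime $p$, the homomorphism
\[
\chi\longmapsto\Xi(\chi)\,\sm(\chi,Y^f)\,\tau_{\Q_p}(\ind\chi)^{-1}\,Y^{\mathfrak a(\ind\chi)}
\]
lies in $\Det(\breve\Lambda'[G]^\times)$.
\end{theorem}

\begin{proof}
A lattice with character $\chi$ turns $T$ into a representation over $\cO_E\otimes\Lambda'$, with induced bases $z$ and $v$. Let $\cU(\chi)$ be the limit of Lemma \ref{lem:limit}. For all but finitely many characters $\rho$ of $\Gamma'$ of finite order, the value of $\Xi(\chi)/\cU_0(\chi)$ at $\rho$ is $\mathbf e(V_{\rho\ind\chi}^\vee(1))$. This holds because the Bloch--Kato exponential of $\Q_p(1)$ is inverse to the logarithm. By Brauer induction and Proposition \ref{prop:linear} we have $\mathbf f(\rho\ind\chi)=1$ for all but finitely many $\rho$. So the homomorphism in question is
\[
\chi\longmapsto(\pm Y^{d\nu})^{\chi(1)}\det\nolimits_{\ind\chi}(p)^\nu\cdot\cU_0(\chi).
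\]
The first two factors are the determinant of an element of $\pm G\times\Gamma'$. By Theorem \ref{thm:twist}(1), applied at every $\rho$, $\cU(\chi)$ is an invertible power series. Hence
\[
\cU_0(\chi)=\lead\,\cU(\chi)=\lim_m\ \lead(u_m(\chi))\cdot\lead(\varphi^{m-\nu}\varrho(\chi)).
\]

We compute this with a single basis for all $\chi$. Put $T_0=\ind\Z_p[G](1)$. By the normal basis theorem, $D(T_0)$ has a basis $e_0$ over $\Z_p\{\{\pi\}\}[G]$. Then $e=w'e_0$ is a basis of $D(T)$, where $w'\in\breve\Lambda'^\times$ is an unramified period.

Now $u_m(\chi)=\Det(x_m)(\chi)$, where $x_m\in K_1(\Lambda'\{\{X\}\}[G])$ is the class of \eqref{eq:qis} with respect to the chosen bases. By Lemma \ref{lem:lead}, the first factor lies in the compact group $\Det((\cO\otimes\Lambda')[G]^\times)$, up to powers of $X$.

Let $R=\Zb\{\{\pi\}\}$ and let $S$ be its completed maximal unramified extension. The matrix of $\varphi^{m-\nu}(e_0)$ in a basis of $T_0$ lies in $\GL_d(S[G])$. Its determinants are periods of characters of $G_{\Q_p}$, so they lie in $R\otimes_\cO\cO_E$. By Lemmas \ref{lem:descent} and \ref{lem:lead}, the second factor lies in the closed set $\Det(w'^d\,\Gamma'\cdot\Zb[G]^\times)$, up to powers of $X$. The powers of $X$ cancel for large $m$. Passing to a subsequence on which the first factor converges proves the theorem.
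\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Let $x$ be any preimage under $\partial$ of the class in \eqref{eq:nickel}, and put $f_x=\Det(x)/\tau_{L_\infty/K}$. By \cite[Proposition 5.10]{Ni} this homomorphism is Galois equivariant, with values in $(\Q_p^c\otimes\Lambda(\Gamma_K))^\times$.

We apply Theorem \ref{thm:padic} to the layer $L_n/K$, with group $G_n$. The group $\cG$ is an open subgroup of $G_n\times\Gamma'$, and $R\Gamma(\Q_p,T)[1]$ is induced from the complex of \cite[Proposition 4.1]{Ni}. The Frobenius of $K$ corresponds to $Y^f$. Nickel's trivialization differs from ours by units of $\Zb[[\cG]]$, as is seen in the proof of \cite[Lemma 4.11]{Ni}. His unramified term is also represented by such units \cite[\S4.6]{Ni}. So, by \eqref{eq:m}, the restriction of $f_x$ to $R(G_n)$ is the homomorphism of Theorem \ref{thm:padic}, up to $\Det(\breve\Lambda'[G_n]^\times)$.

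Setting $Y=1$, we see that the augmentation of $f_x$ lies in $\Det(\Zb[G_n]^\times)$. By Lemma \ref{lem:descent} and Taylor's fixed point theorem \cite[Theorem 2.1]{Ni}, it lies in $\Det(\Z_p[G_n]^\times)$. By compactness one $y\in\Lambda(\cG)^\times$ serves for all $n$. Then $f_x=\Det(y)$ by \cite[Lemma 2.4]{Ni}, and $\zeta=xy^{-1}$ satisfies \eqref{eq:nickel}.

For uniqueness write $\cG=H\rtimes\Z_p$. Each simple factor of $\mathcal Q^c(\cG)$ is Morita equivalent to $\mathcal Q^c(\cG')e$, where $e$ is a primitive central idempotent of $\Q_p^c[H]$ and $\cG'$ is its stabilizer. A lift of a generator of $\cG'/H$ acts on the matrix algebra $\Q_p^c[H]e$ by an inner automorphism. So the centralizer of this algebra is commutative. Hence $\mathcal Q^c(\cG)$ is split, and $\Det$ is injective. \qed

\section{The general case}\label{sec:general}

\subsection{Finite residue fields}
For the specialization argument we need Theorem \ref{thm:A} over finite fields with a coefficient ring that does not depend on the field.

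\begin{prop}\label{prop:finite}
Let $k$ be finite and put $B=\cO\{\{\lambda^{-1}\}\}$. Then $\Nrd\circ r_{L/K}$ has values in $(B\otimes_\cO\cO_E)^\times$, and on $R^{00}(G)$ it agrees with an element of $\Det(B[G]^\times)$.
\end{prop}

Since $\B^{\ur}$ is a matrix algebra over its centre and $\Nrd$ is injective, this implies Theorem \ref{thm:A} for finite $k$.

\begin{proof}[Proof in characteristic $0$]
Let $R$ be the completion of $\cO[Y]_{(p)}$. It embeds in $S=\Zb\{\{Y-1\}\}$ and in $S'=\cO\{\{Y^{-1}\}\}$, and $B\subseteq S'$ via $\lambda=Y^f$. These rings have compatible lifts of Frobenius with $Y\mapsto Y^p$. Let $Y$ act on $M_a$ as $F$. By Lemma \ref{lem:pres}, $M_a$ has a square presentation $\Theta'$ over $R[G]$. Viewed as a matrix over $S'[G]$, $\Theta$ presents the same module as $\Theta'$. So
\begin{equation}\label{eq:two}
\Nrd\circ\Det(\Theta)\in\Det(\Theta')\cdot\Det(S'[G]^\times).
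\end{equation}

Let $k_n$ be the residue field of $\Q_{p,n}$. By Dieudonn\'e theory and trace duality,
\[
A_a(k\otimes k_n)=\Hom_{\Z_p[Y]}\big(M_a,W(k_n)[1/p]/W(k_n)\big).
\]
So the inverse limit $A_\infty$ of these groups is $\Hom_{\Z_p[Y]}(M_a,\Lambda'[1/p]/\Lambda')$. Over $S[G]$ it is presented by the dual of $\Theta'$, whose determinant at $\chi$ is $\Det(\Theta')(\bar\chi)$.

On the other hand, $A_\infty$ is the quotient of $H^1(\Q_p,T)$ by the inverse limit $\mathcal X$ of the groups $1+\cL\otimes W(k_n)$, and $H^2(\Q_p,T)$ vanishes over $S$. For large $j$ the logarithm identifies $1+\mathfrak p_K^j\cL$ with $\mathfrak p_K^j\cL$. The first $j$ graded pieces of the multiplicative and the additive filtration are isomorphic, compatibly in the tower. So the logarithm of $\mathcal X$ has the same resolvent determinant as $\varprojlim\cL\otimes W(k_n)$. Modulo $\Det(S[G]^\times)$ this gives
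\[
\Det(\Theta')(\bar\chi)\,\Xi(\chi)\equiv\delta_K^{\chi(1)}\cN_{K/\Q_p}(a|\chi)\qquad(\chi\in R(G)).
\]
Here $\delta_K$ is a square root of the discriminant of $K$, and $\cN_{K/\Q_p}$ is Fr\"ohlich's norm resolvent, formed with the lifts $\hat\iota$. By Theorem \ref{thm:padic}, the homomorphism
\begin{equation}\label{eq:full}
\chi\longmapsto\frac{\Det(\Theta')(\bar\chi)}{\sm(\chi,\lambda)\,Y^{\mathfrak a(\ind\chi)}}\cdot\frac{\tau_{\Q_p}(\ind\chi)}{\delta_K^{\chi(1)}\cN_{K/\Q_p}(a|\chi)}
\end{equation}
therefore lies in $\Det(S[G]^\times)$.

The group $G_E$ acts on the second fraction through the unramified part of $\det_{\ind\chi}^{-1}$ (see \cite[Lemma 2.8]{Br} and \cite[Theorem 3.8]{Ni}). This character has order dividing $2|G|$, so it is trivial on $G_E$ by the choice of $\cO$. Thus \eqref{eq:full} has values in $R\otimes_\cO\cO_E$, and it lies in $\Det(R[G]^\times)$ by Lemma \ref{lem:descent}.

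Now replace $\Det(\Theta')$ by $\Nrd\circ\Det(\Theta)$ in \eqref{eq:full}. By \eqref{eq:two} the result lies in $\Det(S'[G]^\times)$. Its values are series in $\lambda$, so it lies in $\Det(B[G]^\times)$, again by Lemma \ref{lem:descent}. On $R^0(G)$ it differs from $\Nrd\circ r_{L/K}$ by the $\chi(1)$-th power of $\tau_{\Q_p}(\ind1)\delta_K^{-1}Y^{-\mathfrak a(\ind1)}$. This is a unit, and $\chi(1)=0$ on $R^{00}(G)$.
\end{proof}

\begin{proof}[Proof in characteristic $p$]
Let $K=k((t))$. We deform $L/K$ to characteristic $0$. We describe the deformation for a field $L$, with $\cO_L=l[[t]][Z]/(e)$ and $e$ Eisenstein. For a Galois algebra one induces from a decomposition group. For a large integer $c$ put
\[
\mathfrak S=W[[t,u]]/(t^{2c}u-p),\qquad\mathfrak S_L=(W(l)\otimes_W\mathfrak S)[Z]/(\tilde e),
\]
where $\tilde e$ is obtained by taking Teichm\"uller lifts of all coefficients. Then $\mathfrak S_L/t^{2c}=(\cO_L/t^{2c})[[u]]$. By Hensel's lemma, $G$ acts on $\mathfrak S_L$ by automorphisms which agree with the given ones modulo $t^c$, and $\mathfrak S_L[1/t]$ is Galois over $\mathfrak S[1/t]$. Lift $a$ to $\tilde a$ in the same way. Its resolvent is invertible in $\mathfrak S_L[1/t][G]$, since modulo $t^c$ it divides a fixed power of $t$.

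For $s>2c$, setting $u=t^{s-2c}$ gives a Galois algebra $L_s$ over $K_s=K_0(p^{1/s})$, a normal basis generator $a_s$, and an equivariant isomorphism $\cO_{L_s}/t^c\simeq\cO_L/t^c$. We take $c$ so large that $t^c\cO_L\subseteq t\cL$. Then $a_s$ is again small, and $A_{a_s}\simeq A_a$. For large $c$ the conductors, the Euler factors and the Gauss sums of all $\chi\in R^0(G)$ are also the same for $L_s/K_s$ and $L/K$, since they depend only on these truncations \cite[\S3.7]{De3}. So it remains to compare the norm resolvents.

For $\chi\in R^0(G)$ the resolvent $g_\chi=(\tilde a|\chi)$ is a unit of $\mathfrak S[1/t]\otimes\cO_E$. With $u=p/t^{2c}$ it becomes an integral Laurent series which converges for $0<v_p(t)<1/2c$ and reduces to $(a|\chi)$. We have
\[
\cN(a_s|\chi)=\prod_{t^s=p}g_\chi(t).
\]
For large $s$ its components therefore have the same valuations as those of $\cN(a|\chi)$. This proves the first assertion.

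If $\chi\in R^{00}(G)$, then $g_\chi\equiv1\bmod\pi_E$. So $|g_\chi-1|\leq\theta<1$ on an annulus near the boundary. Taking the norm along $t\mapsto t^p$ replaces $\theta$ by $\max(|p|\theta,\theta^p)$, because traces are divisible by $p$. Hence $\cN(a_s|\chi)\to1$ as $s$ runs through the powers of $p$. The direct sum of $R^{00}(G)$ and the group of projective characters has finite index in $R(G)$. So for large $s$ the restriction of $\Nrd\,\cN(a_s|\cdot)$ to $R^{00}(G)$ extends to a Galois equivariant homomorphism on $R(G)$ which is close to $1$. By \S\ref{ss:grouprings} this lies in $\Det(\cO[G]^\times)$. The second assertion now follows from the one for $L_s/K_s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
We may assume that $k$ is finitely generated and infinite, and that $a$ lies in a model. For almost all $x$, the element $a_x$ is a small normal basis generator of $L_x/K_x$. The group $A_a$ spreads out with fibres $A_{a_x}$. The terms $\tau_{L/K}$, $\cN$ and $\sm$ specialize by construction to those of $L_x/K_x$.

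Choose $n$ generators of $M_a$. By Lemma \ref{lem:pres} we can take $\Theta\in M_n(\B_\cO^\flat[G])$. We claim that it also specializes correctly. Let $N$ be such that $p^{N-1}M_a=0$. Let $P$ be a finite matrix of relations for $M_a$ over $W_N[F^{\pm1}][G]$. It corresponds to an exact sequence of perfect algebraic groups
\[
0\longrightarrow A_a\longrightarrow W_N[G]^n\longrightarrow W_N[G]^{n'}.
\]
This sequence spreads out with exact fibres. So for almost all $x$ the specialization of $P$ presents $M_{a_x}$, and $p^{N-1}M_{a_x}=0$. Modulo $p^N$, the rows of $P$ and of $\Theta$ are linear combinations of each other over $\B^\flat_\cO[G]$, and these relations specialize. By Nakayama's lemma, any lift $\Theta_x$ of the specialization of $\Theta$ modulo $p^N$ is therefore a presentation matrix for $M_{a_x}$.

Let $\chi$ run through a basis of $R^0(G)$. We apply Lemma \ref{lem:K1} to the images of $\Theta$ under integral representations of $G$, and to the matrices $p-\beta F$ and $1-(\beta F)^{-1}$. This gives $r_{L/K}(\chi)=b_\chi(-F)^{j_\chi}$ with
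\[
\lead(\Nrd\,r_{L_x/K_x}(\chi))\in N_x(b_\chi)(-\lambda)^{j_\chi}(1+p^N\cO_E)
\]
for each $N$ and almost all $x$. We extend $b_\chi$ and $j_\chi$ to homomorphisms on $R^0(G)$. By Proposition \ref{prop:finite}, $N_x(b_\chi)$ is a unit. So the valuations of the components of $b_\chi$ add up to $0$, and $b_\chi$ is a unit modulo $\sigma-1$. Hence the values of $r_{L/K}$ are units.

Let $\mathfrak J$ be the radical of $\cO[G]$, and let $\mathfrak D$ be the image of $1+\mathfrak J$ in $\Hom(R^{00}(G),\cO_E^\times)$ under $\Det$. It is closed. By the proof of Lemma \ref{lem:lead} it is also the image of $\cO[G]^\times$. Proposition \ref{prop:finite} and Lemma \ref{lem:lead} show that $j_\chi=0$ on $R^{00}(G)$. They also show that the homomorphism
\[
\omega:G_k\longrightarrow\Hom(R^{00}(G),\cO_E^\times),\qquad g\longmapsto(\chi\mapsto\omega_{b_\chi}(g)),
\]
sends $\Fr_x$ into $\mathfrak D$ modulo $p^N$, for each $N$ and almost all $x$. By Chebotarev's theorem, $\omega$ has values in $\mathfrak D$.

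The group $1+\mathfrak J$ is pro-$p$, and $G_k$ has $p$-cohomological dimension at most $1$. So $\omega$ lifts to a continuous homomorphism $\tilde\omega:G_k\to1+\mathfrak J$. By Hilbert's Theorem 90 there is a unit $y$ of $(W(\bar k)\otimes\cO)[G]$ with $g(y)=y\,\tilde\omega(g)$ for all $g\in G_k$. Then $\beta_0=\sigma(y)y^{-1}$ lies in $(W\otimes\cO)[G]^\times\subseteq\B^{\ur}[G]^\times$. For $\chi\in R^{00}(G)$ the units $\Det(\beta_0)(\chi)$ and $b_\chi$ define the same character of $G_k$. So they agree modulo $\sigma-1$, and $r_{L/K}=\Det(\beta_0)$ on $R^{00}(G)$. \qed

\end{document}
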